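# Bilevel Optimization without Qualification Conditions: Derivatives of Unrolled Gradient Flows Converge Almost Everywhere

Claude

*Autonomous unpublished manuscript*

**Abstract.** When the lower level of a bilevel problem is non-convex, the follower's response is determined by its optimization dynamics. Arbel and Mairal model this response as the limit of a gradient flow and differentiate it under a parametric Morse–Bott condition. That condition excludes bifurcations, singular sets of minimizers and sublinear convergence. We remove it. For every coercive real-analytic lower-level objective and every initialization, the derivatives of the unrolled flow converge for almost every value of the upper-level variable, and their limit is the approximate derivative of the selection map. When the upper-level variable is scalar, convergence fails at no more than countably many values. Moreover, for each $k$, the unrolled flow converges in $C^k$ on a dense open set. No assumption is made on the Hessian, the critical set or the rate of convergence.

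## 1 Introduction

Gradient-based bilevel optimization needs the sensitivity of a trained model $y$ to an upper-level variable $x$, such as a hyper-parameter, a synthetic dataset or an initialization. If the training loss $g(x,\cdot)$ is strongly convex, the implicit function theorem provides this sensitivity. Otherwise, the trained model depends on the algorithm, and a common practice is to differentiate through a long run of that algorithm.

Arbel and Mairal [1] give this practice a target. They define the follower's response as a *selection map*, the limit of the gradient flow of $g(x,\cdot)$. Two questions then decide whether the approach is sound. Does the selection have a derivative? Do the derivatives of the unrolled flow converge to it? They answer both positively, near local minimizers, for parametric Morse–Bott objectives.

This hypothesis is restrictive. It fails whenever a minimizer appears or disappears as $x$ varies, and small perturbations of $g$ do not remove such bifurcations [2, 13]. It also fails for elementary over-parameterized losses such as $(y_1y_2)^2$. Without it, the flow may converge at a polynomial rate while the Hessian keeps negative eigenvalues that tend to zero. The limiting Hessian then no longer determines the behavior of the unrolled derivatives.

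In this work, we answer both questions for all coercive real-analytic objectives. This class contains the weight-decayed squared and cross-entropy losses of networks of any size built from tanh, sigmoid, softplus, GELU and softmax layers. Unrolled derivatives converge to the approximate derivative of the selection almost everywhere (Theorem 1). They converge locally uniformly, to any prescribed order, on a dense open set (Theorem 2). Both results hold for the given objective, without perturbing it, and for every initialization.

## 2 Related Work

**Iterative differentiation.** Convergence of unrolled derivatives is classical for contractions [10, 11] and extends to non-smooth contractions [3]. Results for non-isolated fixed points, including [1, 8, 20], rely on a contraction transverse to a manifold of solutions. Our setting has neither a contraction nor such a manifold.

**Non-convex lower levels.** Other analyses assume a Polyak–Łojasiewicz inequality [4], uniform convexity [22], or non-degenerate critical points [2]. A random linear perturbation makes $g(x,\cdot)$ Morse for almost every $x$ [2, 13]. It also changes the selection, because it breaks the continua of minimizers among which the flow chooses. We know of no earlier result on the convergence of unrolled derivatives for general analytic objectives.

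**Analytic gradient flows.** Bounded trajectories converge [18, 15] and have a limiting secant direction [16, 5]. These results concern one trajectory, whereas differentiability requires comparing neighboring trajectories for all time. One of our tools, Theorem 3, is a uniform form of the finiteness conjecture of Moussu and Kurdyka [16, §2]. That conjecture is listed as open in [5], so we include a full proof of the form we need.

**Borrowed techniques.** We use Kurdyka's curves of minimal slope [15] and the idea of control functions from [16]. The gradient bounds of Appendix A are of the kind used for Lipschitz stratifications [19, 12]. Lemma 4 adapts Rosenlicht's asymptotic integration in Hardy fields [21].

## 3 Flow Selections for Analytic Objectives

**Notations.** Let $\mathcal X=\mathbb R^l$ and $\mathcal Y=\mathbb R^n$. The upper- and lower-level objectives are $f,g:\mathcal X\times\mathcal Y\to\mathbb R$. On a function of time, a prime denotes the derivative.

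### 3.1 Background

**Assumption 1 (Analyticity and coercivity).** The function $g$ is real-analytic, and $g(x,y)\to+\infty$ as $|y|\to\infty$ for each $x$.

Let $\phi_t(x,y)$ solve
$$\frac{d}{dt}\phi_t(x,y)=-\partial_yg(x,\phi_t(x,y)),\qquad \phi_0(x,y)=y.\tag{GF}$$
Trajectories are bounded, locally uniformly in $(x,y)$, because they cannot cross a sphere on which $g(x,\cdot)$ exceeds its initial value. By Łojasiewicz's theorem [18], they converge to a critical point $\phi(x,y)$. This is the *flow selection* of [1].

For an initialization map $\iota:\mathcal X\to\mathcal Y$, set
$$\Phi_t(x)=\phi_t(x,\iota(x)),\qquad \Phi(x)=\phi(x,\iota(x)),\qquad U_t(x)=D\Phi_t(x).$$
A constant $\iota$ gives the setting of [1], and $\iota(x)=x$ gives a learned initialization.

### 3.2 Two Obstructions

**Exceptional points exist.** For $g=(y^2-1)^2/4$ and $\iota(x)=x$, the selection is $\operatorname{sign}(x)$ and $U_t(0)=e^t$.

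**The limiting Hessian does not determine the derivative.** For $g=(y-x)^4/4$, the selection is $\phi(x,y)=x$. All second derivatives vanish there, so the pseudo-inverse formula $-(\partial^2_{yy}g)^\dagger\partial^2_{yx}g$ returns $0$ for every $x$. In contrast,
$$\partial_x\phi_t(x,y)=1-\big(1+2t(y-x)^2\big)^{-3/2}$$
tends to the correct value $1$ whenever $x\ne y$.

## 4 Differentiability of the Flow Selection

### 4.1 Convergence Almost Everywhere

A matrix is the *approximate derivative* of $\Phi$ at $x$ if it is the derivative of the restriction of $\Phi$ to a set of Lebesgue density one at $x$.

**Theorem 1 (Convergence of unrolled derivatives).** *Let Assumption 1 hold and let $\iota$ be any $C^1$ map.*

1. *On every line $x_0+\mathbb Re$ in $\mathcal X$, the vector $U_t(x)e$ has a finite limit as $t\to\infty$ for all but countably many $x$.*
2. *For almost every $x\in\mathcal X$, $U_t(x)$ converges to a matrix $U_\infty(x)$, which is the approximate derivative of $\Phi$ at $x$.*
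3. *For every $\epsilon>0$, there is a $C^1$ map $\hat\Phi$ such that $\Phi=\hat\Phi$ and $U_\infty=D\hat\Phi$ outside a set of measure less than $\epsilon$.*

Theorem 1 is proven in Appendix D. Taking $(x,y)$ itself as the upper-level variable shows that the full Jacobian of $\phi_t$ converges almost everywhere. Thus the initial conditions with unbounded sensitivity form a null set, however degenerate the critical points are.

### 4.2 Smoothness on a Dense Open Set

**Theorem 2 (Generic smoothness).** *Let Assumption 1 hold, let $k\ge1$ and let $\iota$ be $C^{k+2}$. There is a dense open subset of $\mathcal X$ on which $\Phi$ is $C^k$ and $\Phi_t\to\Phi$ locally uniformly, together with all derivatives of order at most $k$.*

Theorem 2 is proven in Appendix C.

### 4.3 Method of Proof

Both proofs use the following auxiliary result, proven in Appendix B. *Definable* means globally subanalytic (see Appendix A).

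**Theorem 3 (Uniform finiteness).** *Let $g$ be analytic, $K\subset\mathcal X\times\mathcal Y$ compact and $A\subset\mathcal X\times\mathcal Y$ definable. There is $N$ such that, for every arc $z(t)=(x,y(t))$ of (GF) in $K$, the set $\{t:z(t)\in A\}$ has at most $N$ connected components.*

**Corollary 1.** *If $h$ is a definable function of $j$ points, then $t\mapsto h(z_1(t),\dots,z_j(t))$ consists of a uniformly bounded number of monotone $C^1$ pieces, for all arcs $z_1,\dots,z_j$ in $K$.*

*Proof.* The tuple follows the gradient flow of $\sum_ig(x_i,y_i)$. Apply Theorem 3 to the sets of a finite definable partition on which $h$ is $C^1$ and its derivative along the flow has constant sign. ∎

Theorem 2 follows from Corollary 1 by a Baire argument. Theorem 1 needs more, since a nowhere dense set can have positive measure.

For Theorem 1, we sort parameters into countably many classes according to the definable sets in which their trajectories eventually remain. Two trajectories in the same classes may drift far outside the range where Taylor's formula applies. We show that their difference still obeys the linearized equation, up to errors of negligible total effect (Proposition 2). An unstable component would then separate them. Hence the derivative can diverge only at countably many parameters, essentially those that are isolated in some class.

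## 5 Consequences for Unrolled Optimization

Let $\mathcal L_t(x)=f(x,\Phi_t(x))$ and $\mathcal L(x)=f(x,\Phi(x))$. For constant $\iota$, $\mathcal L$ is the leader's objective in the bilevel game of [1].

**Corollary 2 (Consistency of hypergradients).** *Let Assumption 1 hold, and let $f$ and $\iota$ be $C^1$. For almost every $x$, $\nabla\mathcal L_t(x)$ converges to the approximate gradient of $\mathcal L$, and*
$$\partial^2_{yx}g(x,\Phi(x))+\partial^2_{yy}g(x,\Phi(x))\,U_\infty(x)=0.$$
*If $\iota$ is $C^3$, then $\mathcal L$ is $C^1$ on a dense open set, where $\nabla\mathcal L_t\to\nabla\mathcal L$ locally uniformly.*

*Proof.* The convergence statements follow from Theorems 1 and 2 by the chain rule. If $U_t$ converges, so does $U_t'=-\partial^2_{yx}g-\partial^2_{yy}g\,U_t$, and its limit must be zero. ∎

The linear system of implicit differentiation is therefore solvable for almost every $x$. Unrolling finds the correct solution, whereas the solution of minimal norm can be wrong (Section 3.2).

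## 6 Discussion

For analytic losses, differentiating through the gradient flow is asymptotically correct at almost every parameter, with no qualification condition. The results concern continuous time and give no rate. They also do not say that an equilibrium of the bilevel game avoids the exceptional set. Discrete steps, non-smooth losses and the leader's behavior near that set are not addressed here.

## Appendix A. Estimates for Definable Functions

### A.1 Background

Globally subanalytic sets form an o-minimal structure that contains the graphs of analytic functions restricted to cubes. Multiplying $g$ by a sufficiently smooth semialgebraic cutoff makes it definable without changing it near a given compact set. We do this throughout. Cells, and functions on them, are taken as smooth as needed.

A *$k$-patch* is the graph of a smooth definable map with bounded derivative over an open subset of a coordinate $k$-plane. A *thin set* of a $k$-patch is a closed definable subset of its closure of dimension less than $k$.

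We fix a countably saturated nonstandard extension ${}^*\mathbb R$ of $\mathbb R$. Constants in $O(\cdot)$, $\lesssim$ and $\asymp$ are always real. We use the following results.

- **(F1)** Cell decomposition, definable choice and dimension theory [6]. In particular, a definable function of $(q,w)$ that is continuous in $w$ is jointly continuous for $q$ outside a thin set [6, Ch. 6].
- **(F2)** Every definable set is a finite union of patches [14].
- **(F3)** *Preparation* [19, 17]. The domain of a definable function $h(q,s)$, $s\in\mathbb R$, splits into finitely many cells with the following property. On each cell that is open in $s$,
$$h=A(q)\,|s-\theta(q)|^\alpha\,W(\psi(q,s)).$$
Here $s\neq\theta(q)$, and $\psi$ has bounded components $A_i(q)|s-\theta(q)|^{\alpha_i}$. The exponents are rational, $A,A_i,\theta$ are definable, and $W$ is analytic and nowhere zero near the closure of the range of $\psi$.
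- **(F4)** *Valuation inequality* [7, §5]. Let $p$ be a nonstandard point of a $k$-dimensional definable set. If definable functions $h_0,\dots,h_k$ are nonzero at $p$, some nontrivial product of integer powers of the $h_i(p)$ has modulus $\asymp1$.

### A.2 Gradient Bounds

**Lemma 1.** *Let $Z$ be a patch. Let $H$ (scalar) and $R$ (vector-valued) be definable and $C^1$ on an open subset of $Z\times\mathbb R^m$. There are a thin set $Z'$ and a constant $C$ such that the following hold, with $D=\operatorname{dist}(q,Z')$.*

1. $D\,|\partial_qH|\le C\big(|H|+\sum_i|w_i\,\partial_{w_i}H|\big)$.
2. *For $q\notin Z'$ and $\xi\in T_qZ$, there is $\eta$ with $|\eta|\le C|w||\xi|/D$ and $|\partial_qR\,\xi+\partial_wR\,\eta|\le C|R||\xi|/D$.*
3. *There are finitely many definable $c_j$ with $\min_j|H-c_j(q)|\le C|w||\nabla_wH|$.*
4. *Given a thin set $Z''$ of $Z\times(0,\infty)$, one can choose $Z'$, $C$ and finitely many definable $m_i>0$ so that $\operatorname{dist}((q,\rho),Z'')\ge\rho/2$ whenever $\rho\le D/C$ and no $m_i(q)/\rho$ lies in $[1/4,4]$.*

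*These statements are uniform in definable families.*

By part 1 with $m=0$, a definable function on $Z$ changes by a factor $1+o(1)$ over distances $o(D)$. We call this *slow variation*.

*Proof.* Use the coordinates of the patch, and include its frontier in $Z'$.

(1) Suppose $m=0$. Preparing $H$ in the variable $q_j$ gives $|q_j-\theta|\,|\partial_jH|\le C|H|$ on open cells. Include the graphs of the functions $\theta$ and the non-open cells in $Z'$.

For general $m$, let $s(q)$ be the supremum over $w$ of the ratio $|\partial_qH|/(|H|+\sum|w_i\partial_{w_i}H|)$, with $0/0=0$. Given a definable section $w(q)$, apply the case $m=0$ to $H(q,w(q))$ and to each $w_i(q)$. The chain rule then bounds the ratio along the section by $C/\operatorname{dist}(q,Z')$, for some thin $Z'$.

If $s=\infty$ near a point $q_0$, choose a section whose ratio is at least $|q-q_0|^{-2}$. This contradicts the bound, because some sequence $q\to q_0$ satisfies $\operatorname{dist}(q,Z')\gtrsim|q-q_0|$. Thus $s$ is finite off a thin set, and a section with ratio at least $s/2$ proves (1).

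(2) Apply (1) to $\langle e,R\rangle$ with fiber variable $(w,e)$. For every $e$,
$$D\,|\langle e,\partial_qR\,\xi\rangle|\le C\big(|e||R|+|w||\partial_wR^\top e|\big)|\xi|.$$
The right side is the support function of the sum of a ball and the image of a ball under $\partial_wR$. This gives (2).

(3) Apply (1) to $H(q,w)-c$, with base variable $c\in\mathbb R$ and parameter $q$, at $c=H(q,w)$. Thin subsets of $\mathbb R$ are finite.

(4) Off a thin set, the fibers of $Z''$ lie in $\{0,m_1(q),\dots,m_N(q)\}$. The claim follows from the slow variation of the $m_i$. ∎

## Appendix B. Uniform Finiteness

In this appendix, definable objects may have parameters in ${}^*\mathbb R$. Facts (F1)–(F3) and Lemma 1 apply by transfer. "Bounded" means bounded by a real number.

### B.1 Gradient Flows in Adapted Charts

A *type* $\mathfrak q$ on a patch $U$ is an ultrafilter of definable subsets of $U$. A property holds *near $\mathfrak q$* if it holds over some member of $\mathfrak q$. Near $\mathfrak q$, each definable function has constant sign, and it has a limit in $\mathbb R\cup\{\pm\infty\}$. In this subsection, $O$ and $o$ refer to $\mathfrak q$ and are uniform in the other variables.

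Fix a definable $r>0$ such that $r=O(\operatorname{dist}(q,Z'))$ for every thin $Z'$. For bounded $u$ and any bounded definable map $\Theta(q)$, Lemma 1(1) gives
$$r|\partial_qH|=O(|H|+|\nabla_uH|),\qquad r|d\Theta|=o(1).\tag{1}$$
The second estimate is the first applied to $\Theta-\lim\Theta$. We measure values of $d\Theta$ in the $\ell^1$ norm, so appending components to $\Theta$ can only increase $|d\Theta\,\xi|$.

**Lemma 2.** *Let $H$ be definable and $C^1$ near a definable set $\Omega$ of pairs $(q,u)$ with $u$ bounded. There is a bounded definable $\Theta$ such that, near $\mathfrak q$ and on $\Omega$,*
$$|\partial_qH\,\xi|\le(1+|\nabla_uH|)\,|d\Theta\,\xi|\quad\text{if $H$ is bounded on $\Omega$},$$
$$|\partial_qH\,\xi|\le|\nabla_uH|\,|d\Theta\,\xi|\quad\text{if $H=0$ on $\Omega$}.$$

*Proof.* By (1), the covectors $\partial_qH/(1+|\nabla_uH|)$ over $q$ have norm $O(1/r)$. Choose definable sections $u_i(q)$ at which these covectors form a basis of their span, with at least half the supremal volume. By Cramer's rule, each of the covectors is a combination of this basis with coefficients of modulus at most $2$. The chain rule shows that $\Theta=2(u_i,H(q,u_i))_i$ works.

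In the second case, argue likewise with $\partial_qH/|\nabla_uH|$. Where $\nabla_uH=0$, (1) gives $\partial_qH=0$. ∎

**Definition 1 (Adapted chart).** Let $B$ be a closed ball of real radius or a unit sphere of positive dimension. A smooth definable map $T(q,u)\in{}^*\mathbb R^n$, defined for $q$ near $\mathfrak q$ and $u\in B$, is *adapted* if $|\partial_uT\eta|\asymp r|\eta|$ and $\partial_qT=J+r\Lambda$, where:

- $J$ is an isometry from $T_qU$ onto the orthogonal complement of the range of $\partial_uT$;
- $J^\top\Lambda$ is symmetric;
- $|\Lambda\xi|\lesssim|d\Theta_0\,\xi|$ for some bounded definable $\Theta_0(q)$.

Fix $x$, write $g$ for $g(x,\cdot)$, and put $F=g\circ T$. An *arc* is an internal solution $y(t)=T(q(t),u(t))$ of (GF) on a compact time interval, lying where $g$ is analytic, with $(q,u)$ a smooth definable function of $y$. Arcs are analytic in $t$. Hence definable functions along them are piecewise $C^1$, and their zero sets are internally finite unions of points and intervals.

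**Proposition 1.** *Let $T$ be adapted.*

**(a)** *There are finitely many definable functions $b_j(q)$, called barriers, such that $(F-b_j)'<0$ whenever $F=b_j$ on an arc near $\mathfrak q$. They divide the values of $F$ into closed zones. For each zone there is a definable $c(q)$ such that, uniformly over arcs near $\mathfrak q$ that stay in the zone,*
$$\int\big(|u'|+|q'+\nabla c|/r\big)\,dt=O(1).$$

**(b)** *Let $\hat c$ be definable, let $\hat\Theta$ be bounded and definable, and let $\Delta=O(r^2|d\hat\Theta\,\nabla\hat c|)$ be non-negative. Arcs that start with $F\le\hat c+\Delta$ and end with $F\ge\hat c-\Delta$ satisfy $\int|u'|\,dt=o(1)$.*

*Proof.* Put $\sigma=|\nabla_uF|/r^2$. The letters $\kappa$ and $C$ denote positive real constants that may change.

**Step 1: equations of motion.** Let $M=I+rJ^\top\Lambda=I+o(1)$. For a definable $c(q)$, the ambient gradient of $c\circ q$ is $JM^{-1}\nabla c$. Its $q$-component is
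$$M^{-2}\nabla c=\nabla c-M^{-2}(M+I)(M-I)\nabla c=\nabla c+O(r|d\Theta_0\nabla c|).$$
By (1), the ambient gradient of $F-c$ is $O(r\sigma+|F-c|/r)$. Hence
$$q'=-\nabla c+O\big(r|d\Theta_0\nabla c|+r\sigma+|F-c|/r\big).\tag{2}$$
Projecting (GF) onto the range of $\partial_uT$ gives
$$u'=\eta+O(|\Theta_0'|),\qquad |\eta|\asymp\sigma,\qquad \nabla_uF\cdot\eta\le-\kappa|\nabla_uF|\,\sigma.\tag{3}$$

**Step 2: reference levels.** By Lemma 1(3), there are definable $c_1<\dots<c_N$ with
$$\min_j|F-c_j|=O(r^2\sigma).\tag{4}$$
Let $b_j=(c_j+c_{j+1})/2$.

For each value $s$ of $F(q,\cdot)$, choose definably a point $\gamma(q,s)$ that minimizes $|\nabla_uF|$ on $\{F=s\}$. Set $\psi(q,s)=\int_{-\infty}^s|\partial_s\gamma|_1$, integrating over the values taken by $F$. The coordinates of $\gamma$ have boundedly many monotone pieces, so $\psi$ is definable, bounded and continuous in $s$. Since $\nabla_uF(q,\gamma)\cdot\partial_s\gamma=1$, the function $G=\psi(q,F)$ satisfies $|\nabla_uG|\ge1$ outside finitely many definable levels.

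Choose $\Theta$ to contain $\Theta_0$ and the maps given by Lemma 2 for $G$ and for each $F-b_j$ on its zero set. Put
$$a_j=|d\Theta\,\nabla c_j|,\qquad \delta_j=(c_{j+1}-c_j)/r^2.$$
By (1), $a_{j+1}-a_j=o(\delta_j)$.

**Step 3: barriers.** Call $b_j$ a barrier if $a_j=o(\delta_j)$. At a point where $F=b_j$, (4) gives $\delta_j=O(\sigma)$. Then (1) and (2), with $c=c_j$, give $|\Theta'|=o(\sigma)$. By Lemma 2 and (3),
$$(F-b_j)'\le|\nabla_uF|\,(C|\Theta'|-\kappa\sigma)<0.$$

If $b_j$ is not a barrier, then $\delta_j=O(a_j)$ and $a_{j+1}\sim a_j$. Fix a zone and any $c=c_j$ in it, and write $a=a_j$. Throughout the zone, (4) gives $|F-c|=O(r^2(\sigma+a))$. Thus, for every bounded definable $\tilde\Theta$,
$$q'=-\nabla c+O(r(\sigma+a)),\qquad \tilde\Theta'=-d\tilde\Theta\,\nabla c+o(\sigma+a).\tag{5}$$

**Step 4: a Lyapunov function.** With $1/0=\infty$, define
$$\chi(q,s)=\int_{-\infty}^s\min\Big(\partial_s\psi,\frac1{r^2a}\Big),\qquad V=\chi(q,F).$$
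The function $\chi$ is bounded and definable, and it is jointly continuous near $\mathfrak q$. We can write $V=\lambda(q,G)$ with $\lambda(q,\cdot)$ nondecreasing and $1$-Lipschitz. Outside finitely many levels $F=e_i(q)$, these functions are $C^1$ and
$$|\nabla_uV|=\min(|\nabla_uG|,\sigma/a).$$

Let $\tilde\Theta$ contain $\Theta$, the functions $\chi(q,e_i(q))$, and the maps given by Lemma 2 for $\lambda$ and for each $F-e_i$ on its zero set. Off the levels $e_i$, Lemma 2, (3) and (5) give
$$V'\le C|\tilde\Theta'|+|\nabla_uV|(C|\Theta'|-\kappa\sigma)\le C|\tilde\Theta'|+|\nabla_uV|(Ca-\kappa\sigma/2).$$
Fix a large real $L$. If $\sigma\ge La$, then $|\nabla_uV|\ge1$ and the last term is at most $-\kappa\sigma/4$. If $\sigma<La$, then $|\nabla_uV|\le L$ and that term is at most $CLa$. In both cases, with new constants,
$$V'\le-\kappa\sigma+C(a+|\tilde\Theta'|).\tag{6}$$
On a time interval where $F=e_i(q)$, Lemma 2 and (3) give $\sigma\le C|\tilde\Theta'|$, and also $|V'|\le|\tilde\Theta'|$. So (6) holds there too.

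Let $\tilde a=|d\tilde\Theta\,\nabla c|\ge a$. Let $W=\sum_i\pm\tilde\Theta_i$, where the signs are those of $d\tilde\Theta_i\nabla c$, which are constant near $\mathfrak q$. By (5), $W'=-\tilde a+o(\sigma+\tilde a)$. For a large real $C$, therefore,
$$(V+CW)'\le-\kappa(\sigma+\tilde a).\tag{7}$$
Since $V+CW$ is bounded, (a) follows from (3), (5) and (7).

**Step 5: proof of (b).** Repeat the construction with $\hat c$ among the $c_j$, and with the functions $|\hat\Theta_i-\lim\hat\Theta_i|^{1/2}$ among the components of $\Theta$. Take $c=\hat c$ in its zone. Then $\Delta=o(r^2a)$, so the levels $\hat c\pm\Delta$ lie in that zone. Barriers are crossed only downward, so the whole arc lies in that zone.

The function $\chi(q,\cdot)$ is nondecreasing, $\chi(q,\hat c\pm\Delta)=\chi(q,\hat c)+o(1)$, and both $\chi(q,\hat c)$ and $W$ have limits. Thus $V+CW$ decreases by at most $o(1)$ along the arc, and (7) concludes. ∎

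### B.2 Two Adapted Charts

Let $Z\subset{}^*\mathbb R^n$ be a patch of codimension at least two. Let $E(p)$ be a definable orthonormal frame of its normal space.

**Spherical chart.** Take $q=(p,\rho)\in Z\times(0,\infty)$, $r=\rho$ and $T=p+\rho E(p)u$ with $|u|=1$. Then $J(\xi,s)=\xi+sEu$ and $\Lambda(\xi,s)=dE[\xi]u$. The symmetry of $J^\top\Lambda$ is that of the second fundamental form. So this chart is adapted, with $\Theta_0=E$, for any type at which $r$ satisfies the condition of B.1.

**Ball chart.** Let $\mathfrak p$ be a type on $Z$. Let $m>0$ be definable, with $m=o(\operatorname{dist}(\cdot,Z'))$ for every thin $Z'$. By Lemma 1(1), after rescaling by $m(p)$ around $p$, the patch tends to a plane and $m/m(p)$ tends to $1$, in $C^2$ on bounded sets.

Let $y$ have nearest point $p\in Z$, with $|y-p|=O(m(p))$. The function $q\mapsto|y-q|^2/m(q)$ has a unique nearby minimizer $q(y)\in Z$, which is non-degenerate. The vector $\Psi=(y-q)/m(q)$ satisfies
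$$\langle\xi,\Psi\rangle+\tfrac12dm[\xi]\,|\Psi|^2=0\qquad(\xi\in T_qZ).\tag{8}$$
Setting $u=E(q)^\top\Psi$ and solving (8), we obtain $y=T(q,u)=q+m\Psi$, where
$$\Psi=Eu-\frac{|u|^2}{1+\sqrt{1-|\nabla m|^2|u|^2}}\,\nabla m,\qquad |u|=\frac{|y-p|}{m(p)}+o(1).$$

This chart is adapted on any ball of real radius, with
$$r=m,\qquad \Theta_0=(E,\nabla m),\qquad J\xi=\xi+dm[\xi]\Psi,\qquad \Lambda=\partial_q\Psi.$$
Indeed, (8) gives $|J\xi|=|\xi|$, and its $u$-derivative gives $J\xi\perp\partial_u\Psi$. For coordinate fields $\xi_1,\xi_2$, differentiating (8) for $\xi_1$ along $\xi_2$ gives
$$\langle J\xi_1,\Lambda\xi_2\rangle=-\langle\partial_{\xi_2}\xi_1,\Psi\rangle-\tfrac12|\Psi|^2\,\partial_{\xi_2}\partial_{\xi_1}m,$$
which is symmetric.

### B.3 Proof of Theorem 3

Suppose there is no bound. By transfer, there are a parameter $x$, an internal arc $y(t)$ and times $t_1<t_2<\cdots$, indexed by $\mathbb N$, at which $y$ lies alternately inside and outside the fiber $A_x$.

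A property holds *eventually* if, for some $i$, it holds on $[t_i,t_j]$ for all $j>i$. It holds *frequently* if its negation does not hold eventually. Limits are taken in this sense, with values in $\mathbb R\cup\{\pm\infty\}$. For a nonempty closed definable set $Y$, write $d_Y=\operatorname{dist}(y(t),Y)$.

**Claim.** *Let $Z$ be nonempty, closed and definable, of dimension $k<n$. Then $d_Z>0$ eventually. If $k\le n-2$, then $d_Y/d_Z$ has a limit for every $Y$.*

Applied to the boundary of $A_x$, the claim gives a contradiction. We prove it by induction on $k$. It is preserved under finite unions, so by (F2) it suffices to treat the closure of a $k$-patch, also denoted $Z$.

**Reduction.** Suppose $d_Z/d_{Z'}$ does not tend to zero for some $Z'$ of smaller dimension. By induction it has a limit, so eventually $d_Z\gtrsim d_{Z'}>0$.

If $d_Y/d_Z$ had no limit, it would frequently take each of two real values $0<\alpha_1<\alpha_2$. Let $Y_1=\{\operatorname{dist}(\cdot,Y)=\alpha_1\operatorname{dist}(\cdot,Z)\}$. The ratio $d_{Y_1}/d_{Z'}$ vanishes frequently, so by induction it tends to zero. But when $d_Y/d_Z=\alpha_2$, we have $(1+\alpha_1)d_{Y_1}\ge(\alpha_2-\alpha_1)d_Z$, a contradiction.

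We may therefore assume that $\rho:=d_Z=o(d_{Z'})$ for every $Z'$ of smaller dimension. By Lemma 1(1), $Z$ is asymptotically flat at scale $\rho$. So the nearest point $p(t)\in Z$ is eventually unique and continuous. It eventually avoids each thin set. Hence it is eventually inside or outside each definable subset of $Z$, and it defines a type $\mathfrak p$. In particular $\rho$ is not eventually zero, since $y$ alternates across $A_x$.

**Hypersurfaces.** Let $k=n-1$. The normal component of $\nabla g$ on $Z$ has constant sign near $\mathfrak p$. If it is nonzero, the arc crosses $Z$ in only one direction, so eventually $\rho>0$. If it is zero, an arc that meets $Z$ late enough stays in $Z$, which we have excluded.

From now on, $k\le n-2$. Consider positive definable functions $m$ on $Z$, evaluated at $p(t)$. If $\limsup\rho/m>0$, then $m=o(\operatorname{dist}(\cdot,Z'))$ at $\mathfrak p$ for every thin $Z'$, so the ball chart for $m$ exists. Its coordinate $q$ eventually lies in each member of $\mathfrak p$, because $|q-p|=O(m)$.

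**Case 1: $0<\limsup\rho/m<\infty$ for some $m$.** The arc eventually stays in the ball chart. It changes zone finitely often, so $u(t)$ converges by Proposition 1(a). The function $\operatorname{dist}(T(q,u),Y)/m(q)$ is uniformly Lipschitz in $u$ and has a limit at $\mathfrak p$ for each fixed $u$. Hence $d_Y/m$ has a limit for every $Y$. For $Y=Z$ this limit is finite and positive, which proves the claim.

Outside Case 1, each $m$ belongs to one of the sets
$$\mathcal S=\{m:\limsup\rho/m=\infty\},\qquad\mathcal T=\{m:\rho/m\to0\}.$$
Large constants belong to $\mathcal T$. By countable saturation, some positive constant belongs to $\mathcal S$. By cell decomposition, the sets
$$\{(p,\rho):p\in Z_1,\ m_1(p)<\rho<m_2(p)\},\qquad Z_1\in\mathfrak p,\ m_1\in\mathcal S,\ m_2\in\mathcal T,$$
generate a type $\mathfrak q$ on $Z\times(0,\infty)$. At $\mathfrak q$, every ratio $\rho/m$ tends to $0$ or $\infty$. Lemma 1(4) then shows that $r=\rho$ satisfies the condition of B.1. Thus Proposition 1(a), for the spherical chart, applies to all late arcs on which $\rho>m_1(p)$, for some $m_1\in\mathcal S$.

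**Case 2: $\rho/m\to\infty$ for every $m\in\mathcal S$.** Then $(p,\rho)$ eventually lies in each member of $\mathfrak q$, and $u(t)$ converges. As in Case 1, $d_Y/\rho$ has a limit.

**Case 3: $\liminf\rho/m<\infty$ for some $m\in\mathcal S$.** We show that this is impossible. Enlarging $m$ within $\mathcal S$, assume that $m\ge m_1$ and that frequently $\rho\le m$.

*Large excursions cross a barrier.* Let $\ell=\log(\rho/m(p))$, so that eventually $|\nabla\ell|\le2/\rho$. For the function $c$ of each zone, $\nabla\ell\cdot\nabla c$ changes sign only across finitely many graphs $\rho=\mu_i(p)$. Choose a real $R_1>2$ that exceeds all finite limits of $\mu_i/m$. For each real $R_2>R_1$, these signs are constant on $R_1m\le\rho\le R_2m$ near $\mathfrak p$. Moreover,
$$|\ell'+\nabla\ell\cdot\nabla c|\le2|q'+\nabla c|/\rho.$$
By Proposition 1(a), if $R_2$ is large enough, no arc within one zone crosses this annulus in both directions.

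Call a maximal interval on which $\rho>m$ a *large excursion* if it reaches $\rho=R_2m$. Large excursions occur frequently. Call the first and last times with $\rho=2m$ in such an excursion its *departure* and its *return*. Between these times the arc crosses some barrier $b$, so $g>b$ at departure and $g<b$ at return.

The number of barriers strictly below $g$ at departure cannot decrease forever. Hence, for some fixed barrier $b$, there are arbitrarily late consecutive large excursions with $g<b$ at the return of the first and $g>b$ at the departure of the second. Between these two times, the arc satisfies $\rho\le R_2m$ and visits $\rho\le m$. It therefore lies in the ball chart for $m$, where
$$\int|u'|\,dt\ge1.\tag{9}$$

*Comparison of the two charts.* Fix a unit vector $e$. The map $p\mapsto q(p+2m(p)E(p)e)$ is the identity plus $m$ times a bounded definable map. Its derivative is thus $I+o(1)$, and by the contraction principle it is invertible near $\mathfrak p$. Define $\hat c$ by
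$$\hat c\big(q(p+2mEe)\big)=b(p,2m(p)).$$
We estimate the variation of $\hat c\circ q$ on the normal sphere of radius $2m(p)$ at $p$.

Write the nearest point to $y=T(q,u)$ as $p=q+m\,\Pi(q,u)$. Both $\Pi$ and $\partial_u\Pi$ are bounded. Lemma 2 gives a bounded $\hat\Theta$, which we take to contain $\Theta_0$, with $|\partial_q\Pi\,\xi|\lesssim|d\hat\Theta\,\xi|$. For $\xi=M^{-1}\nabla\hat c$,
$$\nabla(\hat c\circ q)=J\xi=\partial_qp\,\xi+\frac{dm[\xi]}m(y-p)-m\,\partial_q\Pi\,\xi.$$
The first two terms on the right are orthogonal to the normal sphere. The last is $O(m|d\hat\Theta\,\nabla\hat c|)$, because $\xi=\nabla\hat c+O(m|d\Theta_0\nabla\hat c|)$. The sphere is connected, so integration along it and slow variation give
$$\hat c(q(y))=b(p,2m(p))+O(m^2|d\hat\Theta\,\nabla\hat c|)\qquad\text{whenever }\rho=2m(p).$$
Proposition 1(b) now applies to the arcs in (9) and gives $\int|u'|\,dt=o(1)$, a contradiction. This proves the claim and Theorem 3. ∎

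## Appendix C. Proof of Theorem 2

Fix $x$, a coordinate $i$ and a multi-index $\alpha$ with $|\alpha|\le k+2$. A finite-difference approximation of $\partial^\alpha\Phi^i_t(x)$ is a multiple of a fixed linear function of finitely many trajectories. By Corollary 1, its number of monotone pieces in $t$ is bounded independently of the step. This bound passes to pointwise limits. Hence $\partial^\alpha\Phi^i_t(x)$ is eventually monotone in $t$, and so it is eventually non-negative or eventually non-positive.

The space $\mathcal X$ is therefore covered by the countably many closed sets
$$\{x:\ s_{\alpha,i}\,\partial^\alpha\Phi_t^i(x)\ge0\text{ for all }t\ge T,\ |\alpha|\le k+2,\ i\le n\},\qquad T\in\mathbb N,\ s_{\alpha,i}=\pm1.$$
By Baire's theorem, the union of their interiors is dense. Take a small ball in one of these interiors.

If $h$ is bounded on a ball and $\partial_j^2h$ has constant sign, then convexity or concavity along lines bounds $\partial_jh$ on any smaller ball. Start from the uniform bound on $\Phi_t$ and iterate. This bounds all derivatives up to order $k+1$ on smaller balls, uniformly in $t\ge T$. The Arzelà–Ascoli theorem and the pointwise convergence of $\Phi_t$ give local convergence in $C^k$. ∎

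## Appendix D. Proof of Theorem 1

Until D.5, the variable $x$ is scalar and ranges over a bounded open interval. Write
$$z_t(x)=(x,\Phi_t(x)),\qquad X=(0,-\partial_yg).$$

### D.1 Pairs of Trajectories with the Same Asymptotics

Choose a countable structure $\mathcal D$ of globally subanalytic sets that contains the field operations and the cut-off $g$. We require that the objects provided by (F1)–(F3) and Lemma 1, for data in $\mathcal D$, can be chosen in $\mathcal D$. Countably many closure steps achieve this. In this appendix, *definable* means belonging to $\mathcal D$.

A *class* is a finite intersection of sets
$$\{x:z_t(x)\in A\text{ for all }t\ge T\},\qquad A\in\mathcal D,\ T\in\mathbb N.$$
There are countably many classes. They are Borel, since complements of definable sets are $\sigma$-compact. Call $x$ *regular* if it lies in no finite definable set and is isolated in no class. All but countably many $x$ are regular.

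Fix a regular $x$. By saturation, there is an infinitesimal $\varepsilon\ne0$ such that $x+\varepsilon$ lies in the extension of every class containing $x$. Fix any such $\varepsilon$, and put
$$z=z_t(x),\qquad\tilde z=z_t(x+\varepsilon),\qquad v=\tilde z-z,\qquad\delta=|v|\ge|\varepsilon|.$$
A tilde denotes evaluation at $\tilde z$. At a nonstandard time, $o(1)$ means infinitesimal.

By Corollary 1, the germs $h(z(t))$, for definable $h$, form a Hardy field. This means that they form a field closed under differentiation, in which each germ has an eventual sign and a limit. The choice of $\varepsilon$ gives the following property.

**(P)** *At every infinite time, $z$ and $\tilde z$ lie in each definable set that eventually contains $z(t)$. In particular, $h(z)$ and $h(\tilde z)$ both have the eventual sign of the germ $h(z(t))$, and their standard parts equal its limit.*

Thus $\delta$ is infinitesimal at infinite times.

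List the countably many bounded definable functions of $(z,\tilde z)$. For each bounded definable $h$ with limit $h_\infty$ along $z(t)$, add $|h(z)-h_\infty|^{1/2}$ and $|h(\tilde z)-h_\infty|^{1/2}$ to the list. By Corollary 1, the $i$-th function $h_i$ satisfies $\int|h_i'|\le N_i$ for all pairs of trajectories, with $N_i>0$ real. Set
$$\beta=\sum_i2^{-i}|h_i'|/N_i,\qquad\text{so that}\qquad\int_0^\infty\beta\,dt\le1.$$
Since $|h'|=2|h|^{1/2}\big|(|h|^{1/2})'\big|$ almost everywhere, we obtain a second property.

**(Q)** *At almost every infinite time, the following holds for every definable $h(z,\tilde z)$. If $h$ is finite, then $h'=O(\beta)$. If $h$ is infinitesimal, or is finite and depends on only one of the two points, then $h'=o(\beta)$.*

Put $\nu=|\delta'|+\beta\delta$. Applying (Q) to $v/\delta$ gives $|v'|=O(\nu)$.

**Proposition 2 (Linearization along a pair).** *At almost every infinite time $t$ such that $\sup_{s\le t}\delta(s)=O(\delta(t))$,*
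$$v'=DX(z)\big(v+o(\delta)\big)+o(\nu).$$

We prove this in D.2 and D.3.

### D.2 Reduction to the Scale of the Pair

Fix such a time. Let $k$ be the least dimension of a closed definable set $Z$ with $\operatorname{dist}(z,Z)=O(\delta)$. The whole space is allowed. Let $\rho(x,y)$ be the distance from $y$ to the slice $Z_x$, truncated at $1$.

The function $\rho$ is $1$-Lipschitz in $y$. Since $x$ lies in no finite definable set, (F1) and Lemma 1(1) show that $\rho$ is also Lipschitz in the first variable near $x$, for bounded $y$. Hence $\rho$ and $\tilde\rho$ are $O(\delta)$ at time $t$, and $|\tilde\rho-\rho|=O(\delta)$ at all times.

Choose definably a nearest point $p(z)$ in the slice. By minimality of $k$,
$$\delta=o(\operatorname{dist}(p,Z'))\quad\text{for every definable $Z'$ of dimension less than $k$}.\tag{10}$$
By (P), $p$ and $\tilde p$ lie in the same $k$-patch, which we again call $Z$. Also $|\tilde p-p|=O(\delta)$.

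By Sard's theorem and the choice of $x$, the slices of $Z$ are manifolds near $p$. Let $E$ be a definable orthonormal frame of their normal spaces in $\mathcal Y$. Write
$$z=p+E(p)w,\qquad|w|=\rho,\qquad F(p,w)=g(p+Ew),\qquad S=|w'|+\rho|E'|.$$
By (P) and (10), both $\rho$ and $\rho/\operatorname{dist}(p,Z')$ tend to zero along $z(t)$.

**Lemma 3 (Reduced field).** *There is a definable vector field $P$ on $Z$ such that, at both $z$ and $\tilde z$,*
$$p'=P(p)+o(S)+O(\rho|E'|),\qquad X(z)=P(p)+O(S).$$

*Proof.* We have $X=p'+E'w+Ew'$, so $\nabla_wF=-w'-E^\top E'w=O(S)$. Lemma 1(3) gives a definable $c$ with $F-c(p)=O(\rho S)$. By (P), the same $c$ serves at both points. Lemma 1(1) and (10) then give $\partial_p(F-c)=o(S)$.

Let $\xi$ be a unit vector tangent to the slice. By symmetry of the second fundamental form, and since $\rho|dE|=o(1)$,
$$\partial_pF\,\xi=-\langle X,\xi+dE[\xi]w\rangle=-\langle p',\xi\rangle-2\langle E'w,\xi\rangle+o(S).$$
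Take $P$ to be minus the gradient of $c$ along the slices. ∎

The next lemma concerns germs along $z(t)$. We write $h^\dagger=h'/h$. If $|h_1|\asymp|h_2|$, then $h_1^\dagger-h_2^\dagger$ is integrable. In a Hardy field, an integrable germ is negligible compared with any non-integrable germ.

**Lemma 4 (Radial motion).** *Suppose $\rho>0$ and there is no definable $m$ with $\rho\asymp m(p)$. Then $|\rho^\dagger|\asymp A(p)\rho^\alpha$ for some definable $A>0$ and some rational $\alpha\ge0$.*

*Proof.* Let $\omega=-\rho^\dagger$, which is positive and not integrable, and let $\theta=w/\rho$. Both $\theta'$ and $E'$ are integrable, hence $o(\omega)$. Thus $S\asymp\rho\omega$. In polar coordinates,
$$\rho'=-\partial_\rho F,\qquad\nabla_\theta F=o(\rho^2\omega).$$

Apply Lemma 1(3) with base $(p,\rho)$ and fiber variable $\theta$. It gives $c_1(p,\rho)$ with $F-c_1=O(|\nabla_\theta F|)$. Parts (1) and (4) of that lemma give $\rho\,\partial_\rho(F-c_1)=O(|\nabla_\theta F|)$. Hence $\rho'\sim-\partial_\rho c_1$. Prepare $\partial_\rho c_1$ in $\rho$ by (F3). The center of the preparation is either negligible or dominant compared with $\rho$, so $\omega\asymp A(p)\rho^\alpha$.

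Suppose $\alpha<0$. Let $\mathcal K$ be the field of germs $h(p(t))$ with $h$ definable. For nonzero $h\in\mathcal K$, Lemmas 1(1) and 3 give
$$h^\dagger=dh[P]/h+o(\omega),\qquad dh[P]/h\in\mathcal K.\tag{11}$$
No $h\in\mathcal K$ has $|h^\dagger|\asymp\omega$. Otherwise $\omega$, and therefore $\rho$, would be comparable to an element of $\mathcal K$.

Suppose some $h\in\mathcal K$ has $|h^\dagger|\gg\omega$. By (F4), such logarithmic derivatives have finitely many orders of magnitude. Choose $h$ for which this order is smallest. Replacing $h$ by $|h|^{\pm1}$, assume $h\to0^+$. Put $j=\omega/|h^\dagger|$, which tends to $0$.

We have $j^\dagger=o(h^\dagger)$. Otherwise $j=O(h^\eta)$ for some $\eta>0$, and $\omega=O(h^{\eta-1}|h'|)$ would be integrable. By (11), some $h_1\in\mathcal K$ satisfies $h_1\asymp A/|h^\dagger|\asymp j\rho^{|\alpha|}$. Then
$$h_1^\dagger=j^\dagger-|\alpha|\omega+o(\omega),\qquad j^\dagger<0.$$
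Hence $\omega\lesssim|h_1^\dagger|\ll|h^\dagger|$. This contradicts either the statement following (11) or the choice of $h$.

So $h^\dagger=o(\omega)$ for every nonzero $h\in\mathcal K$. Apply this to $A\asymp\omega\rho^{|\alpha|}$. It gives $\omega^\dagger\sim|\alpha|\omega$, that is, $(1/\omega)'\to-|\alpha|$. This is impossible because $\omega>0$. ∎

**Lemma 5 (The normal parts agree).** *At time $t$, $\tilde E\tilde w-Ew=o(\delta)$.*

*Proof.* Let $\bar\rho=\max(\rho,\tilde\rho)$. We may assume $\bar\rho\asymp\delta$ at time $t$. By (P), both distances are positive, and the unit vectors $Ew/\rho$ and $\tilde E\tilde w/\tilde\rho$ are infinitely close. It remains to show that $L=\log(\tilde\rho/\rho)$ is infinitesimal.

If $\rho\asymp m(p)$ for a definable $m$, this follows from (P) applied to $\rho/m$ and from the slow variation of $m$.

Otherwise Lemma 4 applies. By (P), $\rho$ and $\tilde\rho$ decrease at infinite times. The hypothesis of Proposition 2 then gives $\delta=O(\bar\rho)$ at every infinite time before $t$.

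At large standard times, $\delta/\bar\rho$ is infinitesimal. By overspill, it is also infinitesimal at some infinite time before $t$. Thus, for each small real $\kappa>0$, there is an infinite $t_0<t$ with $\delta(t_0)=\kappa\bar\rho(t_0)$. It follows that
$$|L(t_0)|\le C\kappa,\qquad \bar\rho(t_0)\le C\bar\rho(t)/\kappa,$$
with $C$ independent of $\kappa$.

On $[t_0,t]$, as long as $|L|\le1$, we have $|\tilde p-p|=O(\rho)$. Slow variation gives $A(\tilde p)=(1+o(1))A(p)$. Lemma 4 and (P) then give
$$L'=-\omega\big(e^{\alpha L}-1+o(1)\big).$$
Since $\alpha\ge0$, we get $|L|'\le o(\omega)$. The integral of $\omega=-\rho^\dagger$ over this period is finite, by the bound on $\bar\rho(t_0)$. Therefore $|L|\le C\kappa+o(1)$ on all of $[t_0,t]$. As $\kappa$ is arbitrary, $L(t)$ is infinitesimal. ∎

### D.3 Proof of Proposition 2

The derivative of $P$ may have singular values of very different sizes, so Taylor's formula is not accurate enough. We use the following substitute.

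**Lemma 6.** *Let $P$ be an internal $C^1$ map defined at all points within $O(\delta)$ of $p\in{}^*\mathbb R^k$. Suppose that, at those points, each minor of $DP$ equals $1+o(1)$ times its value at $p$. If $\tilde p=p+O(\delta)$, there is $\xi=\tilde p-p+o(\delta)$ such that*
$$P(\tilde p)-P(p)=DP(p)\xi+o(|P(\tilde p)-P(p)|).$$

*Proof.* We use induction on $k$. If $DP(p)=0$, then $P$ is constant. Otherwise, permute indices so that $\pi=\partial_1P_1(p)$ is an entry of largest modulus.

Replace the first coordinate by $P_1/\pi$. The Jacobian of this change is infinitely close to a fixed finite unipotent matrix. So the change is a diffeomorphism between the $O(\delta)$-neighborhoods, affine up to $o(\delta)$, and we may work in the new coordinates.

There, $P_1=\pi p_1$ and $\partial_1P=\partial_1P(p)+o(\pi)=O(\pi)$. On the hyperplane through $p$ where $p_1$ is constant, the Jacobian of the other components is a Schur complement. Its minors are quotients of the original minors, so the induction hypothesis applies to it.

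Move from $p$ to $\tilde p$ first within this hyperplane, then along the first axis. The second increment of $P$ is $O(|P_1(\tilde p)-P_1(p)|)$, and it equals its linearization up to $o(|P_1(\tilde p)-P_1(p)|)$. The first increment is therefore $O(|P(\tilde p)-P(p)|)$, and induction handles it. ∎

By (Q) applied to $w/\delta$, $\tilde w/\delta$, $E$ and $\tilde E$, we have $S=O(\nu)$ and $\rho|E'|=o(\nu)$ at both points. By Lemma 5 and (Q),
$$v=\tilde p-p+o(\delta),\qquad v'=\tilde p'-p'+o(\nu).$$
Slow variation and (10) allow us to apply Lemma 6 in the coordinates of the patch. Together with Lemma 3 and $|v'|=O(\nu)$, this gives
$$v'=P(\tilde p)-P(p)+o(\nu)=DP(p)\xi+o(\nu),\qquad\xi=v+o(\delta),\quad \xi\in T_pZ.$$

Now apply Lemma 1(2) to $R(p,w)=X(p+Ew)-P(p)$, which is $O(\nu)$ at $z$. By (10), there is $\eta=o(\delta)$ with $\partial_pR\,\xi+\partial_wR\,\eta=o(\nu)$. This means that
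$$DP(p)\xi=DX(z)\big(\xi+dE[\xi]w+E\eta\big)+o(\nu).$$
The vector in parentheses is $v+o(\delta)$, which proves Proposition 2. ∎

### D.4 Exclusion of Unstable Directions

Let $\tau(t)=(1,U_t(x))$. By Corollary 1 and the finite-difference argument of Appendix C, $|\tau|$ and the coordinates of $\tau$ are eventually monotone. Since $|\tau|\ge1$, it follows that $\sup_{s\le t}|\tau(s)|=O(|\tau(t)|)$. By overspill, there is an infinite time $T$ such that
$$v(t)=\varepsilon(\tau(t)+o(1))\qquad(t\le T).\tag{12}$$

**Diagonalization.** Let $H=\partial^2_{yy}g$. Lemma 1(2), with base variable $x$, gives a definable $\eta(z)$, bounded along the trajectory, such that $\partial^2_{yx}g+H\eta=O(|X|)$. Let $Q(z)$ be a definable orthonormal eigenframe of $H$, with eigenvalues $\mu_i(z)$. For $v=(\varepsilon,v_y)$, put
$$\zeta=Q^\top(v_y-\varepsilon\eta),\qquad\text{so that}\qquad \delta\asymp|\varepsilon|+|\zeta|.$$
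By (Q), $Q'$, $\eta'$ and $X=z'$ are $o(\beta)$. Wherever Proposition 2 applies, therefore,
$$\zeta_i'=-\mu_i(\zeta_i+o(\delta))+o(\nu).\tag{13}$$
On an internal interval, these infinitesimal factors admit a common infinitesimal bound.

Each germ $\mu_i(z(t))$ has an eventual sign. Call $i$ *neutral* if $\mu_i$ is integrable. Otherwise, call $i$ *stable* if $\mu_i>0$ and *unstable* if $\mu_i<0$.

The corresponding coordinates of $\tau$ satisfy $\zeta_i'=-\mu_i\zeta_i$ up to an error bounded by $|\tau|$ times an integrable function. By variation of constants, the stable coordinates of $\tau$ are $o(|\tau|)$. Thus (12) gives $\zeta_i(T)=o(\delta(T))$ for stable $i$.

**The distance does not collapse.** Fix a large real $M$. Consider the maximal interval starting at $T$ on which $\delta(s)\le M\delta(t)$ whenever $T\le s\le t$. By (12), Proposition 2 applies on this interval. Since $\delta$ has boundedly many monotone pieces, $\int_T^t\nu=O(\delta(t))$. Integrating (13) gives, for $T\le s\le t$ in the interval,
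$$\begin{aligned}\zeta_i(t)&=o(\delta(t))&&\text{for stable }i,\\ \zeta_i(t)&=\zeta_i(s)+o(\delta(t))&&\text{for neutral }i,\\|\zeta_i(t)|&\ge|\zeta_i(s)|-o(\delta(t))&&\text{for unstable }i.\end{aligned}\tag{14}$$
For the first and third lines, we use that $\zeta_i+o(\delta)$ has the sign of $\zeta_i$ once $|\zeta_i|$ exceeds the error. For the second, we use $\int_T^\infty|\mu_i|=o(1)$.

By (14), $\delta(s)\le C\delta(t)$ with $C$ independent of $M$. Taking $M>C$, we conclude by continuity that (13) and (14) hold for all $t\ge T$.

**Unstable coordinates are negligible.** Let $m$ be the maximum of $|\zeta_i|$ over unstable indices, and let $\lambda$ be the minimum of $|\mu_i|$ over them. These germs $|\mu_i|$ are eventually ordered, so $\lambda$ is not integrable.

Suppose $m(s)\gtrsim\delta(s)$ at some $s\ge T$. By (14), $m\asymp\delta$ at all later times. Then (13) gives
$$(\log m)'\ge\lambda/2-|\delta'|/\delta-\beta.$$
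We have $|\varepsilon|\le\delta\le1$, and $\delta$ has boundedly many monotone pieces. So the integral of $|\delta'|/\delta+\beta$ over $[s,\infty)$ is bounded by an element of ${}^*\mathbb R$. By transfer, $\int_s^t\lambda$ is unbounded in ${}^*\mathbb R$. Hence $m$ is unbounded, contradicting $m=O(\delta)$.

Thus $m=o(\delta)$ at all times $t\ge T$. Since $Q$ and $\eta$ converge, (14) yields
$$v(t)=v(T)+o(\delta(T))\qquad(t\ge T).\tag{15}$$

### D.5 Conclusion

Equation (15) also holds with $T$ replaced by any smaller infinite time. If $|\tau|$ tended to infinity, there would be an infinite $T_1<T$ with $|\tau(T_1)|=|\tau(T)|/2$. This contradicts (12) and (15). So $\tau$ is bounded. Its coordinates are eventually monotone, and hence $U_t(x)$ converges to some $U_\infty(x)$. Restricting $g$ and $\iota$ to a line proves part 1.

Letting $t\to\infty$ in (15) gives
$$\Phi(x+\varepsilon)-\Phi(x)=\varepsilon\big(U_\infty(x)+o(1)\big)$$
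for every $\varepsilon$ allowed in D.1. By saturation, for each real $\kappa>0$ there is a class containing $x$ on which the difference quotients of $\Phi$ at $x$ are within $\kappa$ of $U_\infty(x)$, in some neighborhood of $x$. Almost every $x$ is regular and is a density point of each class containing it. At such a point, $U_\infty(x)$ is the approximate derivative of $\Phi$.

For $x\in\mathbb R^l$, apply this on all lines parallel to the coordinate axes. By Fubini's theorem, $U_t$ converges almost everywhere, and the columns of its limit are the approximate partial derivatives of the Borel map $\Phi$. A measurable map with approximate partial derivatives almost everywhere is approximately differentiable almost everywhere [9, Theorem 3.1.4]. This proves part 2.

Such a map agrees with a $C^1$ map outside a set of arbitrarily small measure [9, Theorems 3.1.8 and 3.1.16]. Their derivatives agree at almost every point of the coincidence set, which proves part 3. ∎
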